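\documentclass[12pt]{amsart}
\usepackage{amsthm, amssymb, hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Cal}[1]{\mathcal{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ini}{in}
\title[commuting matrices with few generators]{Similarity Classes of Commuting Matrices with Few Generators and the Dimension of the Hilbert Scheme of Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the number of $n$-dimensional $\F_q[x_1,\dotsc,x_k]$-modules with at most $\rho$ generators, up to isomorphism. For every $k\geq4$ we prove that its degree of growth in $q$ is asymptotic to $\frac{k^2}{4}(\rho/k!)^{2/k}n^{2-2/k}$ as $n\to\infty$. For $\rho=1$ this determines the asymptotic dimension of the Hilbert scheme of $n$ points in affine $k$-space, in every characteristic, and shows that the families constructed by Iarrobino in 1972 are asymptotically the largest. For $k=3$ we determine the constant within a factor of $2$.
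\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Fix integers $k\geq3$ and $\rho\geq1$. A $k$-tuple of commuting $n\times n$ matrices over $\F_q$ makes $\F_q^n$ a module over the polynomial algebra in $k$ variables. Two tuples are simultaneously similar exactly when their modules are isomorphic.

\begin{defn}
Let $c^{\rho}_{n,k}(q)$ be the number of simultaneous similarity classes of such tuples whose module can be generated by $\rho$ vectors. Its \textbf{degree} in characteristic $p$ is
$$e_{n,k}(p)=\limsup_{q=p^i,\ i\to\infty}\ \log_q c^{\rho}_{n,k}(q).$$
\end{defn}

For $\rho=1$ these are the classes with a cyclic vector. Let $R$ be the polynomial algebra in $k$ variables over a field, $\m$ the ideal of the origin, and $F=R^\rho$. The submodules of $F$ of colength $n$ are the points of a scheme $\Quot^n(F)$. For $\rho=1$ it is the Hilbert scheme $\Hilb^n(\mathbb A^k)$. Denote its dimension by $d_{n,k}$. An $n$-dimensional module is a quotient of $F$ in at most $q^{\rho n}$ ways. So the Lang--Weil estimate \cite{LW} gives, in characteristic $p$,
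\begin{equation}\label{ELW}
d_{n,k}-\rho n\leq e_{n,k}(p)\leq d_{n,k}.
\end{equation}
Put
$$C_k=\frac{k^2}{4}\left(\frac{\rho}{k!}\right)^{2/k}.$$
We recall the construction of Iarrobino \cite{Iar}.

\begin{prop}\label{Plow}
We have $d_{n,k}\geq(C_k+o(1))\,n^{2-2/k}$.
\end{prop}
\begin{proof}
Let $h_r=\rho\binom{r+k-1}{k-1}$ and $n_r=\rho\binom{r+k-1}{k}+\lfloor h_r/2\rfloor$. Take the largest $r$ with $n_r\leq n$. Every subspace between $\m^{r+1}F$ and $\m^rF$ is a submodule, and those of colength $n_r$ form a Grassmannian of dimension $\lfloor h_r^2/4\rfloor$. Intersect them with a fixed submodule of colength $n-n_r$ whose quotient is supported away from the origin. Since $r\sim(k!\,n/\rho)^{1/k}$ and $h_r\sim kn/r$, the bound follows.
\end{proof}

\subsection{Large Matrices Over Finite Fields}
Sharma \cite{Sharma} counted all the similarity classes of commuting $k$-tuples for $n\leq4$. In \cite{Sharma2} he found their growth for fixed $n$ as $k\to\infty$. We fix the algebra and the number of generators, and let $n\to\infty$.

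\begin{theorem}\label{Tmain}
Let $k\geq4$ and $\rho\geq1$. Over every field,
$$\lim_{n\to\infty}\frac{d_{n,k}}{n^{2-2/k}}=C_k.$$
Hence $e_{n,k}(p)\sim C_kn^{2-2/k}$ for every prime $p$. In particular,
$$\dim\Hilb^n(\mathbb A^k)\sim\frac{k^2}{4\,(k!)^{2/k}}\;n^{2-2/k}.$$
For $k=3$ we have $\limsup d_{n,3}/n^{4/3}\leq2C_3$.
\end{theorem}

For example, $\dim\Hilb^n(\mathbb A^4)\sim\sqrt{2/3}\;n^{3/2}$.

Iarrobino used Proposition~\ref{Plow} to show that the Hilbert scheme is reducible. Brian\c{c}on and Iarrobino \cite{BI} proved that its dimension lies between two constant multiples of $n^{2-2/k}$. Ramkumar and Sammartano \cite{RS} improved the upper constant for $k=3$ by estimating tangent spaces. Segal \cite{Segal} studied the corresponding count of ideals of finite index. To our knowledge, the exact constant was not known for any $k\geq3$. Our results leave two questions open:
\begin{itemize}
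\item Is $C_3$ the correct constant for $k=3$?
\item Does $\log_qc^\rho_{n,k}(q)$ have the same asymptotics when $q$ is fixed?
\end{itemize}

In Section~\ref{S2} we reduce to counting the submodules of a thin layer along the boundary of a monomial staircase. Most of this layer is a union of slabs. We convert submodules of slabs into lattices by evaluating along generic curves, and we build the lattices one curve at a time. (Adding one eigenline at a time is familiar from affine Springer fibres \cite{KL}.) The main new point is the branching rule of Section~\ref{S3}. Roughly, a step either raises a certain rank and has at most the corank many parameters, or it does not and has at most the rank many. This produces the factor $\frac14$ in Section~\ref{S4}. An isoperimetric inequality finishes the proof in Section~\ref{S5}.

\subsection*{Notations}
Dimension is unchanged by field extension, so we work over an algebraically closed field $\Bbbk$. Put $d=k-1$, name the variables $x_0,\dotsc,x_d$, and write $x=x_0$. We identify a monomial of $F$ with its exponent, which lies in one of $\rho$ copies of $\Z_{\geq0}^k$. The \emph{staircase} of a monomial submodule is the set of monomials outside it.

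A set $\Cal S$ of monomials is \emph{convex} if it contains every monomial lying between two of its members under divisibility. It is then the basis of a module $N(\Cal S)$, in which products that leave $\Cal S$ are zero. For a finite dimensional module $N$, let $D(N)$ be the dimension of the variety of all its submodules.

\section{Staircases}\label{S2}
We use two standard facts.

\emph{Gluing.} Let $N'\subseteq N$ be modules. The submodules $I\subseteq N$ with given intersection $I'=I\cap N'$ and given image $I''\subseteq N/N'$ form an affine space over $\Hom_R(I'',N'/I')$, if there are any.

\emph{Degeneration.} The number $D(N)$ is upper semicontinuous in flat families of finite dimensional modules, because the varieties of submodules form a projective family. In particular, it does not decrease on passing to the associated graded module of a filtration.

\begin{lemma}\label{Lgen}
A submodule of colength $g\geq1$ in $\Bbbk[x_1,\dotsc,x_d]^\rho$ is generated by $O(g^{1-1/d})$ elements.
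\end{lemma}
\begin{proof}
Passing to an initial submodule, we may assume it is monomial. Let $B=\lceil g^{1/d}\rceil$. A line parallel to an axis contains at most one minimal generator. So at most $\rho(B+1)^{d-1}$ minimal generators have all exponents $\leq B$. Each of the others lies on such a line containing more than $B$ monomials of the staircase. There are at most $dg/B$ of these lines.
\end{proof}

Let $D_0(n)$ be the dimension of the part of $\Quot^n(F)$ where the quotient is supported at the origin. Let $\Delta(n,H)$ be the dimension of the variety of submodules of $F/\m^HF$ of colength at most $n$.

\begin{lemma}\label{Ltrunc}
For $H\geq k$, we have $D_0(n)\leq\Delta(n,H)+O\bigl(n(n/H)^{1-1/d}\bigr)$.
\end{lemma}
\begin{proof}
Put $B=\lfloor H/k\rfloor$ and $\eta=1-1/d$. We bound the fibres of $I\mapsto I+x^BF$. Let $M=F/I$, and let $J_j$ be the image of $I\cap x^jF$ in $x^jF/x^{j+1}F$. We may fix the colengths $g_j$ of the $J_j$. They are non-increasing, with sum at most $n$, and the kernel of $x$ on $x^jM$ has dimension $g_j$.

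First choose $I\cap x^BF$, by descending induction on $j\geq B$. The choice of $J_j$ has dimension $O(g_j^\eta g_j)$, by Lemma~\ref{Lgen} applied to the tangent space $\Hom(J_j,x^jM/x^{j+1}M)$. As $x$ kills $J_j$, gluing it has dimension $O(g_j^\eta g_{j+1})$. Then glue the given image of $I$ in $F/x^BF$, which has dimension $O(\sum_{j<B}g_j^\eta g_B)$. The total is at most a constant times
$$\sum_jg_j^\eta\min(g_j,g_B)\leq ng_B^\eta\leq n(n/B)^\eta.$$
Repeat this for each variable. The resulting submodule contains $\m^HF$.
\end{proof}

A monomial submodule is \emph{Borel-fixed} if it is preserved by all substitutions $x_i\mapsto x_i+\lambda x_j$ with $i<j$. For an integer $T\geq1$, let $\lfloor\alpha\rfloor_T$ and $\lceil\alpha\rceil_T$ be obtained by rounding each exponent of $\alpha$ down, or up, to a multiple of $T$.

\begin{lemma}\label{Lshell}
Let $1\leq T\leq H$. There exist a Borel-fixed monomial submodule $I_0\supseteq\m^HF$ of colength at most $n$, with staircase $\Sigma$, and a convex set $\Cal S$ of monomials of degree less than $H$, such that
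\begin{equation}\label{Eshell}
\lfloor\alpha\rfloor_T\in\Sigma\quad\text{and}\quad\lceil\alpha\rceil_T\notin\Sigma\qquad\text{for all }\alpha\in\Cal S,
\end{equation}
and $\Delta(n,H)\leq D(N(\Cal S))+O\bigl((H/T)^kH^k\bigr)$.
\end{lemma}
\begin{proof}
Work in $F/\m^HF$, and take an irreducible component $\Cal Z$ of dimension $\Delta(n,H)$. It is stable under $GL_k\times GL_\rho$. Give the variables increasing positive integer weights, and give weights to the basis of $F$, so that the monomials of degree less than $H$ have distinct weights. Let $\ini(I)$ be spanned by the highest terms of the elements of $I$.

On a dense open set $\Cal Z^0$, the submodule $\ini(I)$ is a fixed $I_0\in\Cal Z$. It indexes the Pl\"ucker coordinate of largest weight that is not identically zero on $\Cal Z$. A substitution $x_i\mapsto x_i+\lambda x_j$, with $i<j$, that moved $I_0$ would produce a non-zero coordinate of larger weight. So $I_0$ is Borel-fixed. (This is the usual argument for generic initial ideals; see \cite[\S15.9]{Eis}.)

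Call a monomial of degree less than $H$ \emph{marked} if $T$ divides all its exponents. For $I\in\Cal Z^0$, every element $f$ has a normal form $\bar f$ modulo $I$ in the span of $\Sigma$. Record the element $\alpha-\bar\alpha$ for each marked $\alpha\notin\Sigma$. Record the functional ``coefficient of $\alpha$ in $\bar f$'' for each marked $\alpha\in\Sigma$. These records have $O((H/T)^kH^k)$ parameters.

Let $\mathfrak a$ be generated by the recorded elements. Let $\mathfrak b$ be the largest submodule killed by the recorded functionals. Then $\mathfrak a\subseteq I\subseteq\mathfrak b$. By degeneration, the $I$ with given records form a set of dimension at most $D(\ini\mathfrak b/\ini\mathfrak a)$. Every marked monomial outside $\Sigma$ lies in $\ini\mathfrak a$, and no marked monomial of $\Sigma$ lies in $\ini\mathfrak b$. Hence the monomials of $\ini\mathfrak b$ outside $\ini\mathfrak a$ form a convex set satisfying \eqref{Eshell}. Take the set for which $D$ is largest.
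\end{proof}

\section{Branching Rules of Lattices}\label{S3}
Let $K$ be an algebraically closed field and $\oo=K[[t]]$. Let $\Lambda$ be an $\oo$-lattice in a $K((t))$-space $V$ of dimension $g$. An endomorphism $W$ of $\Lambda$ has a Smith form
\begin{equation}\label{ESmith}
We_j=t^{d_j}f_j\qquad(0\leq d_j\leq\infty),
\end{equation}
where $(e_j)$ and $(f_j)$ are bases of $\Lambda$. Put $r_i(\Lambda)=|\{j:d_j<i\}|$. This is the least number of generators of $W(\Lambda/t^i\Lambda)$, and
\begin{equation}\label{Elen}
\len\Lambda/(W\Lambda+t^i\Lambda)=\sum_{j=1}^i\bigl(g-r_j(\Lambda)\bigr).
\end{equation}

\begin{defn}
A \textbf{branch} of $\Lambda$ of depth $b$ is a lattice $\Lambda^+=\Lambda\oplus\oo v$ with $Wv=wv+\zeta$, where $w\in t^b\oo$ and $\zeta\in\Lambda$. Its \textbf{type} is the set $S$ of those $i\in\{1,\dotsc,b\}$ for which $r_i(\Lambda^+)>r_i(\Lambda)$.
\end{defn}
For $S\subseteq\{1,\dotsc,b\}$ we write $\sigma(i)=|S\cap[1,i]|$.

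\begin{lemma}\label{Ltype}
For a branch of type $S$, we have $r_i(\Lambda^+)\geq r_i(\Lambda)$ for all $i$. For $i\leq b$, the image of $\oo\zeta$ in $\Lambda/(W\Lambda+t^i\Lambda)$ has length $\sigma(i)$.
\end{lemma}
\begin{proof}
The module $W(\Lambda/t^i\Lambda)$ is a submodule of $W(\Lambda^+/t^i\Lambda^+)$, which gives the first claim. Let $l_i$ be the length in the second. Clearly $l_i-l_{i-1}\in\{0,1\}$. Since $t^i$ divides $w$, passing to $\Lambda^+$ increases the left side of \eqref{Elen} by $i-l_i$. Hence $r_i(\Lambda^+)-r_i(\Lambda)=l_i-l_{i-1}$.
\end{proof}

Now let $Y,Z$ be endomorphisms of $\Lambda$. Fix integers $1\leq b\leq c$ and a set $S\subseteq\{1,\dotsc,b\}$. For $a\in K$, put $W_a=Y+aZ$ and
$$\Lambda_a=\{v\in\Lambda:t^{\sigma(i)}v\in W_a\Lambda+t^i\Lambda\text{ for }1\leq i\leq b\}.$$
This lattice is $W_a$-stable and contains $W_a\Lambda+t^b\Lambda$.

Let $y=t^b\bar y$ and $z=t^c\bar z$, where $\bar y,\bar z\in K[t]$ have degree at most $c$, and put $w_a=y+az$. We call $(a,a',y,z)$ \emph{generic} if $a$, $a'$ and the coefficients of $\bar y,\bar z$ are algebraically independent over a subfield over which $\Lambda,Y,Z$ are defined.

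\begin{lemma}\label{Lbranch}
Let $(a,a',y,z)$ be generic, and put
$$\Phi=\{\varphi\in V/\Lambda:(W_a-w_a)\varphi\in\Lambda_a,\ \ (W_{a'}-w_{a'})\varphi\in\Lambda_{a'}\}.$$
Let $r_i=r_i(\Lambda)$ be computed for $W_a$, and let $\mu_i=\min(r_i,g/2)$. Then
\begin{equation}\label{Ebranch}
\len\Phi\leq\sum_{i\in S}(g-\mu_i)+\sum_{i\in[1,c]\setminus S}\mu_i.
\end{equation}
\end{lemma}
\begin{proof}
Adding to $S$ an index $i\leq b$ with $r_i>g/2$ can only enlarge $\Phi$, and does not change the right side. So assume $S$ contains all such indices. Write $W=W_a$, $\Lambda'=\Lambda_a$ and $e=c-b$. Consider three lattices containing $\Lambda$:
\begin{align*}
\Psi_0&=\{\varphi\in V:t^b\varphi\in\Lambda',\ W\varphi\in\Lambda'\},\\
\Psi_1&=\{\varphi\in V:t^b\varphi\in\Lambda',\ t^eW\varphi\in\Lambda'\},\\
\Psi_2&=\{\varphi\in V:t^c\varphi\in\Lambda',\ W\varphi\in\Lambda'\}.
\end{align*}
We first show that
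\begin{equation}\label{Espec}
\len\Phi\leq\min\bigl(\len\Psi_1/\Lambda,\ \len\Psi_2/\Lambda\bigr).
\end{equation}
It suffices to work inside $t^{-M}\Lambda/\Lambda$ for an arbitrary $M$. There $\Phi$ is the kernel of a map of finite dimensional $K$-spaces. This map depends algebraically on the parameters, as long as $a,a'$ stay in a dense open set on which the lattices $\Lambda_a$ form an algebraic family. So its kernel is smallest at generic parameters.

Take $w=\lambda t^b$ with $\lambda\in K$. Specialize to $z=t^c/\tau$ and $y=w-az$, with $\tau\in K^*$. The conditions defining $\Phi$ become
$$(W-w)\varphi\in\Lambda',\qquad\bigl(\tau(W_{a'}-w)-(a'-a)t^c\bigr)\varphi\in\Lambda_{a'}.$$
Specialize $\tau$ to $0$, divide by $a'-a$, and then specialize $a'$ to $a$. We find that $\len\Phi$ is at most the length of the solution space of
$$(W-\lambda t^b)\varphi\in\Lambda',\qquad t^c\varphi\in\Lambda'.$$
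At $\lambda=0$ these are the conditions for $\Psi_2$. For every $\lambda$ they imply $t^eW\varphi\in\Lambda'$. Keep this condition and the first one, and specialize $\lambda$ to $\infty$. This gives the conditions for $\Psi_1$, and proves \eqref{Espec}.

Next we estimate $\Psi_1$. In the bases \eqref{ESmith} we have $\Lambda'=\bigoplus t^{\varepsilon_j}\oo f_j$, where $\varepsilon_j$ is the number of indices $1\leq i\leq\min(d_j,b)$ outside $S$. Hence
$$\len t^{-b}\Lambda'/\Lambda=\sum_{i\in S}g+\sum_{i\in[1,b]\setminus S}r_i,\qquad t^{-|S|}\Lambda\subseteq t^{-b}\Lambda'.$$
The module $\Psi_1/\Lambda$ is the kernel of $t^eW\colon t^{-b}\Lambda'/\Lambda\to V/\Lambda'$. The images of the vectors $t^{-|S|}e_j$ with $d_j<b$ span a module of length at least
$$\sum_{d_j<b}\bigl(|S\cap(d_j,b]|-e\bigr)=\sum_{i\in S}r_i-er_b.$$
Therefore
\begin{equation}\label{EPsi}
\len\Psi_1/\Lambda\leq\sum_{i\in S}(g-r_i)+\sum_{i\in[1,b]\setminus S}r_i+er_b.
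\end{equation}
The same bound without the term $er_b$ holds for $\Psi_0$. By our assumption on $S$, the two sums in \eqref{EPsi} are at most the terms $i\leq b$ of \eqref{Ebranch}.

\textbf{When $r_b\leq g/2$:} Here $r_b\leq\mu_i$ for $b<i\leq c$, and we are done.

\textbf{When $r_b>g/2$:} Here $\mu_i=g/2$ for $b<i\leq c$. Let $d'_j$ be the Smith exponents of $W$ on $\Lambda'$. The lengths of $\Psi_0/\Lambda'$, $\Psi_1/\Lambda'$ and $\Psi_2/\Lambda'$ are
$$\sum_j\min(b,d'_j),\qquad\sum_j\min(b,d'_j+e),\qquad\sum_j\min(c,d'_j).$$
Each $j$ contributes to at most one of $\len\Psi_1/\Psi_0$ and $\len\Psi_2/\Psi_0$, and it contributes at most $e$. So one of these two lengths is at most $eg/2$. Now \eqref{Espec} gives $\len\Phi\leq\len\Psi_0/\Lambda+eg/2$, which proves \eqref{Ebranch}.
\end{proof}

\section{The Case of Slabs}\label{S4}
Fix positive integers $m,\ell,\theta$.
\begin{defn}
Let $\beta\in\frac1m\Z^d$ satisfy $1\leq\beta_1\leq\dots\leq\beta_d$. A \textbf{slab} of slope $\beta$, side $\ell$ and thickness $\theta$ is a translate of a convex set of exponents $(v_0,v)\in\Z\times\{0,\dotsc,\ell-1\}^d$ on which
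$$0\leq v_0+\beta\cdot v-\kappa<\theta,$$
for some fixed $\kappa\in\frac1m\Z$.
\end{defn}

\begin{prop}\label{Pslab}
Let $N=\bigoplus_QN(\Cal S_Q)$, where the $\Cal S_Q$ are finitely many slabs of slopes $\beta_Q$, side $\ell$ and thickness $\theta$. Let $L=\ell+\theta$, let $g$ be $L^d$ times the number of slabs, and put
$$\Gamma_j=L^{2d}\sum_{Q,Q'}\min(\beta_{Q,j},\beta_{Q',j}).$$
Then
$$D(N)\leq\tfrac14\Gamma_2+2mg\max_Q\beta_{Q,1}^2\qquad\text{and}\qquad D(N)\leq\tfrac12\Gamma_1.$$
\end{prop}
\begin{proof}
Let $\Cal Z$ be a reduced irreducible component of the variety of submodules of $N$. Take an algebraically closed field $K$ of infinite transcendence degree over $\Bbbk$, and a point $J\in\Cal Z(K)$ that is generic over $\Bbbk$. Make $\oo=K[[t]]$ an algebra over $K[x]$ by $x=t^m$. Write $N_\oo$ and $J_\oo$ for the extensions of scalars.

\textbf{From submodules to lattices:} Let $P_Q=\oo[X_1,\dotsc,X_d]$, with $x_j$ acting as $t^{m\beta_{Q,j}}X_j$ for $j\geq1$. Let $P=\bigoplus P_Q$ and $\Theta=m(\theta+1)$. Send $(v_0,v)\in\Cal S_Q$ to the monomial $t^{m(v_0+\beta_Q\cdot v-\kappa_Q)}X^v$. Let $\widetilde P$ be the $\oo[x_1,\dotsc,x_d]$-submodule generated by these monomials and $t^\Theta P$. By convexity, $N_\oo$ is a quotient of $\widetilde P/t^\Theta P$. Since all slopes are at least $1$, this last module involves only those $X^v$ with $0\leq v_j<L$.

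Attach $L^d$ points of $\oo^d$ to each $Q$, and number all these points $p_1,\dotsc,p_g$. If $p_s$ is attached to $Q$, put $b_s=m\beta_{Q,1}$ and $c_s=m\beta_{Q,2}$. Choose the numbering so that $c_1\geq c_2\geq\dots\geq c_g$. Take the coordinates of $p_s$ to be polynomials in $t$ of degree $c_s$. Choose all their coefficients, and two more elements $a,a'\in K$, algebraically independent over $\Bbbk(J)$.

Evaluation at these points is a surjection $P\to\oo^g$. For each $Q$, the matrix of values of the $L^d$ monomials $X^v$ with $v_j<L$ is invertible modulo $t$. So $\widetilde P/t^\Theta P$ embeds in $(\oo/t^\Theta)^g$, and $N_\oo$ is a subquotient of $\oo^g$.

Let $\widetilde J\subseteq\widetilde P$ be the inverse image of $J_\oo$. Its image in $\oo^g$ is a lattice, whose dual in $V=K((t))^g$ is
$$\Lambda=\Bigl\{(\lambda_s)\in V:\sum_s\lambda_sf(p_s)\in\oo\text{ for all }f\in\widetilde J\Bigr\}.$$
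It is stable under the diagonal matrices $Y$ and $Z$ with entries $y_s=t^{b_s}p_{s,1}$ and $z_s=t^{c_s}p_{s,2}$.

Let $V_s$ be spanned by the first $s$ coordinate vectors, and write
$$\Lambda^{(s)}=\Lambda\cap V_s=\Lambda^{(s-1)}\oplus\oo v_s.$$
The lattice $\Lambda^{(s-1)}$, with its two operators, depends only on $J$ and $p_1,\dotsc,p_{s-1}$. Hence $(a,a',y_s,z_s)$ is generic for it. For both $W_a$ and $W_{a'}$, the lattice $\Lambda^{(s)}$ is a branch of $\Lambda^{(s-1)}$ of depth $b_s$. As $a,a'$ are generic, the two types agree. Call this type $S_s$.

\textbf{The tangent space:} Keep the $p_s$ and $a,a'$ fixed, and let $J$ vary in $\Cal Z_K$. Our point $J$ is still generic over the field that these parameters generate. So near $J$, the lattices $\Lambda^{(s)}$ form algebraic families, their images in $V_s/V_{s-1}$ are constant, and $W_a,W_{a'}$ have constant rank on $\Lambda^{(s)}/t^i\Lambda^{(s)}$ for $i\leq b_s$.

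A tangent vector to $\Cal Z_K$ at $J$ therefore moves $\Lambda$ to $(1+\epsilon\xi)\Lambda$, where $\epsilon^2=0$ and $\xi\in\End V$ satisfies $\xi V_s\subseteq V_{s-1}$ for all $s$. On the moved lattice, $W$ is conjugate to $W+\epsilon[W,\xi]$. Since the ranks are constant and $\Cal Z_K$ is reduced, we have for $W=W_a$ and $W=W_{a'}$:
\begin{itemize}
\item[$(*)$] $[W,\xi]$ preserves $\Lambda$. On each $\Lambda^{(s)}/t^i\Lambda^{(s)}$ with $i\leq b_s$, it maps the kernel of $W$ into the image of $W$.
\end{itemize}
These conditions are $\oo$-linear. Let $\Cal T$ be the $\oo$-module of strictly triangular $\xi$ satisfying $(*)$, modulo those that preserve $\Lambda$.

The tangent space $T_J\Cal Z_K$ lies in $\Hom_{K[x]}(J,N_K/J)$. By flat base change and duality, this module tensored with $\oo$ embeds in $\End V/\End\Lambda$. So the subspaces $t^jT_J\Cal Z_K$, $0\leq j<m$, of $\Cal T$ are independent. Thus
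\begin{equation}\label{ET}
m\dim\Cal Z\leq\len\Cal T.
\end{equation}

\textbf{One step:} Let $\Cal T_s\subseteq\Cal T$ consist of the $\xi$ with $\xi\Lambda^{(s)}\subseteq\Lambda$. An element of $\Cal T_{s-1}$ has a representative that vanishes on $V_{s-1}$. The map $\xi\mapsto\varphi=\xi v_s$ embeds $\Cal T_{s-1}/\Cal T_s$ in $V_{s-1}/\Lambda^{(s-1)}$. Write $Wv_s=wv_s+\zeta$. Then
\begin{equation}\label{Ephi}
(W-w)\varphi=[W,\xi]v_s\in\Lambda^{(s-1)}.
\end{equation}
Let $i\leq b_s$. By Lemma~\ref{Ltype}, the kernel of $W$ modulo $t^i$ contains a vector of $t^{\sigma(i)}v_s+\Lambda^{(s-1)}$. So $(*)$ gives
$$t^{\sigma(i)}(W-w)\varphi\in W\Lambda^{(s-1)}+t^i\Lambda^{(s-1)}+\oo\zeta.$$
On a submodule of colength at most $2b_s^2$, this holds without the term $\oo\zeta$, for both choices of $W$ and all $i\leq b_s$. That submodule lies in the module $\Phi_s$ given by Lemma~\ref{Lbranch} for $\Lambda^{(s-1)}$ and $S_s$. Hence
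\begin{equation}\label{Estep}
\len\Cal T\leq\sum_s\bigl(\len\Phi_s+2b_s^2\bigr).
\end{equation}

\textbf{Adding up the steps:} For each $i\geq1$, put
$$U_i(s)=\max\{\mu(s-\mu):\mu\in\mathbb R,\ 0\leq\mu\leq r_i(\Lambda^{(s)})\}\leq s^2/4.$$
The maximum defining $U_i(s-1)$ is attained at
$$\mu=\min\bigl(r_i(\Lambda^{(s-1)}),(s-1)/2\bigr).$$
By Lemma~\ref{Ltype}, this $\mu$ is also allowed for $U_i(s)$. So $U_i(s)-U_i(s-1)\geq\mu$. If $i\in S_s$, then $\mu+1$ is allowed, and the difference is at least $s-1-\mu$. These are the terms of \eqref{Ebranch} for a lattice of rank $s-1$. Therefore
$$\len\Phi_s\leq\sum_{i=1}^{c_s}\bigl(U_i(s)-U_i(s-1)\bigr).$$
The indices $s$ with $c_s\geq i$ form an initial segment, say of length $g_i$. So the sum over $s$ telescopes:
$$\sum_s\len\Phi_s\leq\frac14\sum_ig_i^2=\frac14\sum_{s,s'}\min(c_s,c_{s'})=\frac m4\,\Gamma_2.$$
With \eqref{ET} and \eqref{Estep}, this proves the first bound.

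For the second bound, use only \eqref{Ephi}. The length of $\Cal T_{s-1}/\Cal T_s$ is at most the valuation of the determinant of $W-w$ on $V_{s-1}$. By genericity this is $\sum_{s'<s}\min(b_s,b_{s'})$. So $\len\Cal T\leq\frac m2\Gamma_1$.
\end{proof}

\section{The General Case}\label{S5}
Let $p$ be the characteristic of $\Bbbk$, or $p=2$ if the characteristic is $0$. Given $n$, let $r$ be the power of $p$ with $n^{1/k}\leq r<pn^{1/k}$. Fix an integer $A\geq k$. Apply Lemma~\ref{Lshell} with
$$H=Ar,\qquad T=\lfloor r/\log r\rfloor.$$
As $k\geq3$, its error term is $o(r^{2d})$. So it remains to bound $D(N(\Cal S))$.

\subsection{The Limit Staircase}
Let $\Omega$ be the disjoint union of $\rho$ copies of $[0,\infty)^d$. For $u\in\Omega$, put
$$h_n(u)=\frac1r\,|\{v_0:(v_0,\lfloor ru\rfloor)\in\Sigma\}|.$$
These functions are non-increasing in each variable, bounded by $A$, and zero outside the copies of $[0,A]^d$. Any sequence of values of $n$ tending to infinity has a subsequence along which $n/r^k$ converges and $h_n$ converges at all rational points. Then $h_n$ converges to a non-increasing function $h$ at all points where $h$ is continuous. We work along such a subsequence.

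A function that is non-increasing in each variable is differentiable almost everywhere \cite{CC}. Put
$$\beta_j=-\frac{\partial h}{\partial u_j},\qquad\nu=\int_\Omega h\leq\lim\frac{n}{r^k}.$$

\begin{lemma}\label{Lslope}
At almost every point, either $\beta=0$ or $1\leq\beta_1\leq\dots\leq\beta_d$.
\end{lemma}
\begin{proof}
The gradient vanishes almost everywhere on each level set. So we may assume that $h(u)$ and all the $u_j$ are irrational. We may also assume that $h$ is differentiable at $u$ and continuous at all rational translates of $u$.

For infinitely many $i$, the digit of $p^{-i}$ in the base $p$ expansion of $h(u)$ is non-zero. For such $i$ and large $n$, Lucas' theorem shows that $\binom{rh_n(u)}{rp^{-i}}\neq0$ in $\Bbbk$. Apply $x_0\mapsto x_0+x_1$ to the monomial $(rh_n(u),\lfloor ru\rfloor)$ of $I_0$, and let $n\to\infty$. Writing $\mathbf e_j$ for the unit vectors, we get
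$$h(u+p^{-i}\mathbf e_1)\leq h(u)-p^{-i}.$$
Hence $\beta_1\geq1$. In the same way, the digits of $u_j$ and the substitution $x_j\mapsto x_j+x_{j+1}$ give $h(u+p^{-i}(\mathbf e_{j+1}-\mathbf e_j))\leq h(u)$ for infinitely many $i$. Hence $\beta_{j+1}\geq\beta_j$.
\end{proof}

Define
$$G_j=\int_\Omega\int_\Omega\min(\beta_j(u),\beta_j(u'))\,du\,du'=\int_0^\infty|\{\beta_j>\tau\}|^2\,d\tau.$$

\begin{lemma}\label{Liso}
If $k\geq4$, then $G_2\leq4C_k\nu^{2-2/k}$. If $k=3$, then $G_1\leq4C_3\nu^{4/3}$.
\end{lemma}
\begin{proof}
We may assume $\nu>0$. Put $\gamma=k(\rho/k!)^{1/k}\nu^{1-1/k}$, so that the claimed bound is $\gamma^2$. For a bounded set $E\subseteq\Omega$ of positive measure, let $m_j(E)=\nu^{-1}\int_Eu_j\,du$. We claim that
\begin{equation}\label{Emom}
m_1(E)\cdots m_d(E)\geq(|E|/\gamma)^k.
\end{equation}
A diagonal change of variables of determinant $1$ makes all the $m_j$ equal. For given $|E|$, their sum is least when $E$ consists of $\rho$ equal simplices $\{\sum u_j\leq l\}$. In that case $|E|=\rho l^d/d!$ and $\nu m_j=l|E|/k$, and \eqref{Emom} is an equality. This proves the claim.

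Since $h$ is non-increasing, integration along lines gives
\begin{equation}\label{Eparts}
\int_\Omega u_j\beta_j\,du\leq\nu\qquad(1\leq j\leq d).
\end{equation}
Suppose $\beta\neq0$ on $E$. Lemma~\ref{Lslope} and \eqref{Eparts} show that all $m_j(E)\leq1$. In particular $|E|\leq\gamma$.

Let $k\geq4$ and $E_\tau=\{\beta_2>\tau\}$. Drop the factor $m_1\leq1$ from \eqref{Emom}, and compare arithmetic and geometric means:
$$\frac1{k-2}\sum_{j=2}^dm_j(E_\tau)\geq(|E_\tau|/\gamma)^{k/(k-2)}\geq(|E_\tau|/\gamma)^2.$$
The last step uses $k\geq4$. For $j\geq2$, we have
$$\int_0^\infty m_j(E_\tau)\,d\tau=\nu^{-1}\int_\Omega u_j\beta_2\,du\leq1,$$
by $\beta_2\leq\beta_j$ and \eqref{Eparts}. Integrating over $\tau$ gives $G_2\leq\gamma^2$.

For $k=3$, take $E_\tau=\{\beta_1>\tau\}$. Then
$$\tfrac12\bigl(m_1(E_\tau)+m_2(E_\tau)\bigr)\geq(|E_\tau|/\gamma)^{3/2}\geq(|E_\tau|/\gamma)^2,$$
and we integrate in the same way.
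\end{proof}

\subsection{Cutting into Slabs}
\begin{lemma}\label{Lcut}
We have $\limsup D(N(\Cal S))/r^{2d}\leq\min(G_2/4,\,G_1/2)$.
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<1/2$. Implied constants in this proof depend only on $k,\rho,A$.

Divide each copy of $[0,A)^d$ into half-open cubes $Q$ of side $\delta$. Write $2Q$ and $3Q$ for their concentric dilates. Call $u\in Q$ \emph{regular} if it satisfies the conclusion of Lemma~\ref{Lslope}, if $3Q\subseteq\Omega$, and if
$$|h(u')-h(u)+\beta(u)\cdot(u'-u)|\leq\varepsilon\delta\qquad\text{for all }u'\in3Q.$$
Almost every point is regular once $\delta$ is small enough. Call $Q$ \emph{bad} if its regular points have measure less than $(1-\varepsilon)|Q|$. Fix $\delta$ so small that the bad cubes have total volume at most $\varepsilon$.

In each other cube choose a regular point $u_Q$. At every regular point $u\in Q$ we have $|\beta_j(u)-\beta_j(u_Q)|\leq4\varepsilon$. Call $Q$ \emph{flat} if $\beta(u_Q)=0$, and \emph{sloped} otherwise. Let $m=\lceil1/\varepsilon\rceil$, and obtain $\beta_Q$ by rounding the coordinates of $\beta(u_Q)$ up to multiples of $1/m$.

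Let $\Cal S_Q$ consist of the $(v_0,v)\in\Cal S$ with $v/r\in Q$. Ordering the cubes lexicographically gives a filtration of $N(\Cal S)$ with quotients $N(\Cal S_Q)$. By degeneration we may replace $N(\Cal S)$ by
$$\bigoplus_QN(\Cal S_Q)=N_{\rm bad}\oplus N_{\rm sloped}\oplus N_{\rm flat}.$$

Suppose $Q$ is not bad. The functions $h_n$ are monotone and converge to $h$ on a dense set. So for large $n$, they are within $O(\varepsilon\delta)$ of an affine function of gradient $-\beta_Q$ throughout $2Q$. By \eqref{Eshell} and $T=o(r)$, the values of $v_0+\beta_Q\cdot v$ on $\Cal S_Q$ lie in an interval of length $O(\varepsilon\delta r)$.

\textbf{The sloped cubes:} These give slabs of side $\ell=\lceil\delta r\rceil$ and thickness $\theta=O(\varepsilon\delta r)$. Their number and their slopes do not depend on $n$. So the error term in Proposition~\ref{Pslab} is $o(r^{2d})$. Also $\beta_{Q,j}\leq\beta_j(u)+5\varepsilon$ at all regular points $u\in Q$. Hence
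$$\limsup D(N_{\rm sloped})/r^{2d}\leq(1+O(\varepsilon))\min(G_2/4,G_1/2)+O(\varepsilon).$$

\textbf{The other cubes:} For a direct sum $N$ of modules $N(\Cal S_Q)$, let $X_i(N)$ be the number of maximal segments parallel to the $x_i$-axis in the sets $\Cal S_Q$. On every subquotient of $N$, the kernel of $x_0$ has dimension at most $X_0(N)$. Also $N$ has a filtration with $X_1(N)$ quotients, each of which is uniserial and killed by $x_0$. So gluing gives
\begin{align*}
D(N)&\leq X_1(N)X_0(N),\\
D(N'\oplus N)&\leq D(N')+D(N)+X_1(N)X_0(N').
\end{align*}

The whole sum has $X_0=O(r^d)$. It also has $X_1=O(r^d)$ for large $n$. Indeed, by \eqref{Eshell}, a line of direction $(1,\dotsc,1)$ meets $\Cal S$ in at most $2T$ points. So $|\Cal S|=o(r^k)$. A segment of length $l$ is cut into at most $2+l/(\delta r)$ pieces, and there are $O(r^d)$ segments before cutting.

Finally, $X_0(N_{\rm bad})$ and $X_1(N_{\rm flat})$ are $O(\varepsilon r^d)$. Glue $N_{\rm sloped}$ onto $N_{\rm bad}$, and then glue on $N_{\rm flat}$. We get
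$$D(N(\Cal S))\leq D(N_{\rm sloped})+O(\varepsilon r^{2d}).$$
Now let $\varepsilon\to0$.
\end{proof}

\subsection{Calculating the Growth of $d_{n,k}$}
Let $C=C_k$ if $k\geq4$, and $C=2C_3$ if $k=3$. Note that $r^{2d}=(r^k)^{2-2/k}$. Lemmas~\ref{Lshell}, \ref{Liso} and \ref{Lcut} apply along a subsequence of any sequence of values of $n$. So for each fixed $A$,
$$\limsup_{n\to\infty}\frac{\Delta(n,Ar)}{n^{2-2/k}}\leq C.$$
The error term of Lemma~\ref{Ltrunc} is $O(A^{-(1-1/d)}n^{2-2/k})$, with a constant independent of $A$. Letting $A\to\infty$ gives $\limsup D_0(n)/n^{2-2/k}\leq C$. So for every $\varepsilon>0$ there is a constant $B$ such that $D_0(n)\leq(C+\varepsilon)n^{2-2/k}+B$ for all $n$.

A finite dimensional quotient of $F$ is the direct sum of its parts at the points of its support, and each point has $k$ parameters. Since $2-2/k>1$,
$$d_{n,k}\leq\max_{n_1+\dots+n_l=n}\ \sum_{i=1}^l\bigl(k+D_0(n_i)\bigr)\leq(C+\varepsilon)n^{2-2/k}+(k+B)n.$$
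Together with Proposition~\ref{Plow} and \eqref{ELW}, this proves Theorem~\ref{Tmain}. \qed

\end{document}
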